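\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbK}{\mathbb K}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\lt}{\langle t\rangle}
\newcommand{\cs}{c_{\rm s}}
\newcommand{\cp}{c_{\rm p}}
\newcommand{\sump}{\sideset{}{'}\sum}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[1]{\medskip\noindent{\it #1}.}
\allowdisplaybreaks

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large\bf Elastodynamics of swelling porous solids without\\[.2em]
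viscosity: global smooth solutions in three dimensions}

\bigskip\bigskip

{\small
\noindent{\bf Abstract}.
The finite-strain equations of a saturated hyperelastic solid with inertia are
studied in $\R^3$, with the flow of the solvent as the only source of
dissipation. Small localized perturbations of any stable isotropic state at
which the solid actually swells are shown to generate unique global smooth
solutions, with globally invertible deformations. No viscosity, no higher
gradient, and no null condition is imposed, although a dry solid in general
develops singularities from arbitrarily small data. Pressure waves die out,
whereas shear waves survive and scatter. The result covers several diffusants,
and also classical nonlinear thermoelasticity with its full quadratic
nonlinearity. All estimates are uniform with respect to an added Kelvin-Voigt
viscosity, and the inviscid limit is justified for all times.
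\par}

\section{Introduction}

Rocks, tissues, and gels are elastic solids permeated by a fluid that can move
through them. Their continuum theory goes back to Biot \cite{Biot41,Biot72}.
For soft materials it is posed at finite strain, and swelling is usually
described by splitting the deformation gradient into an elastic factor and a
dilation depending on the solvent content, see, e.g., \cite{CheAna10,DuSoFi10}.
In its basic form the theory has one dissipative mechanism, namely Darcy's (or
Fick's) law for the solvent.

The mathematical treatment has relied on further mechanisms. Roub\'\i\v cek and
Stefanelli \cite{RouSte23} obtain global weak solutions of the dynamic problem,
for large data, after adding a Kelvin-Voigt viscosity and a higher-order
viscosity. The latter makes the velocity Lipschitz continuous and so excludes
singularities. Whether singularities would otherwise occur is left aside.
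Lagrangian theories combine viscosity with a strain-gradient energy to the same
end \cite{KruRou19,Mach24,MieRou20}. Here we remove all these terms and ask:
{\it can the flow of the solvent alone keep the motion of an elastic solid
smooth for all times?}

There are reasons to doubt it. In a dry isotropic solid, genuinely nonlinear
pressure waves blow up from arbitrarily small compactly supported data, as shown
by John \cite{John84}. The global results of Sideris \cite{Side00} and Agemi
\cite{Agem00} require a null condition, which is a nongeneric restriction on the
material. Diffusion does not smooth elastic waves, and at the linear level it
does not act on shear waves at all. The theory of dissipative
hyperbolic-parabolic systems \cite{Kawa83,UmKaSh84} is therefore not applicable.
Moreover, shear waves decay only like $1/t$, which is not integrable.

The same difficulty is well known in nonlinear thermoelasticity, whose equations
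have the same structure. In one dimension there are no shear waves. Small
solutions are then global \cite{Slem81}, while large ones break down
\cite{DafHsi86}. In three dimensions, Racke \cite{Rack90a} and Ponce and Racke
\cite{PonRac90} proved global existence for small data under degeneracy
assumptions that remove quadratic terms in the displacement, and Racke
\cite{Rack90b} showed that such terms can make plane waves blow up. Radial
symmetry, which again eliminates shear waves, is treated in \cite{JiMuRa98};
see \cite{JiaRac00} for an account of the subject. To our knowledge, the
small-data problem in $\R^3$ for a general isotropic material has remained open,
both for heat and for solvent diffusion.

We answer it affirmatively in Theorem~\ref{thm}. The stored energy is an
arbitrary smooth isotropic function. It is only asked to be linearly stable at
the reference state, and the coupling between dilation and solvent content must
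not vanish there. For the swelling energies mentioned above, the latter simply
means that the swelling stretch has a nonzero derivative. We obtain global
smooth solutions, their decay, and scattering of their shear part. The smallness
threshold does not depend on a Kelvin-Voigt viscosity $\nu\in[0,1]$, and viscous
solutions converge to inviscid ones uniformly on $[0,\infty){\times}\R^3$.

The mechanism is that diffusion and isotropy dispose of complementary
interactions. Diffusion makes the pressure waves decay in $L^2$, even though the
undamped shear waves keep generating them. This takes care of every interaction
involving a pressure wave, in particular of the one responsible for John's
blow-up. What remains is the action of two shear waves on a third one, and this
vanishes to leading order by isotropy.

The tools have well-known origins. The vector fields, the interior decay
estimate, and the use of two energies of different order are due to Klainerman
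and Sideris \cite{KlaSid96,Side00}. The null structure of isotropic shear waves
was exploited in \cite{Agem00,Side00} and, for incompressible solids, by Sideris
and Thomases \cite{SidTho07}. Viscosity is handled by an idea of Kessenich
\cite{Kess09}, see also \cite{CLLM19}, and our Fourier energy is of the type
introduced in \cite{Kawa83,UmKaSh84}. The closest combination of damping and
dispersion that we know is by Hu and Zhao \cite{HuZha20}, for a compressible
viscoelastic system with bulk viscosity but no shear viscosity. Here the damping
is indirect and has no smoothing effect on the waves. A key point is that it
still yields the borderline rate $1/t$, without logarithmic loss, for all
vector-field derivatives, including the scaling field under which diffusion is
not invariant.

The theorem concerns small perturbations, in the whole space, of a state that
may itself be strongly swollen. It does not replace the large-data theory of
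\cite{RouSte23}, and in view of \cite{DafHsi86} smoothness cannot be expected
for large data. Bounded and anisotropic bodies are not covered.

Section~\ref{sec-model} introduces the model and its energy balance.
Section~\ref{sec-anal} contains the assumptions, the linear estimates, and the
main theorem with its proof.

\section{The model}\label{sec-model}

We first write the equations for one solvent and then embed them in a slightly
more general system. Table~1 lists the main symbols.

\begin{center}
\fbox{
\begin{minipage}[t]{0.44\linewidth}\small\smallskip
$u$ displacement, $v=\dot u$ velocity,\\
$H=\nabla u$, $F=I+H$,\\
$z$ solvent content,\\
$\mu$ chemical potential, $\theta=\mu-\mu_*$,\\
$Z=(H,\theta)$, $V=(v,H,\theta)$,\\
$W$ stored energy, $\Psi$ its Legendre transform
\smallskip\end{minipage}
\begin{minipage}[t]{0.46\linewidth}\small\smallskip
$\cs,\cp$ shear and drained pressure-wave speeds,\\
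$\alpha$ storage coefficient,\\
$\beta$ coupling coefficient,\\
$\bbK,\kappa$ mobility,\\
$\nu\bbD$ viscosity, $\nu=0$ being allowed,\\
$\bbP$ projection onto divergence-free fields
\smallskip\end{minipage}}

\smallskip{\small{\sl Table 1.} Main symbols.}
\end{center}

\subsection{Geometric preliminaries}

The reference configuration is a homogeneous equilibrium filling $\R^3$, with
unit mass density and solvent content $z_*$. It may be swollen and
hydrostatically stressed. The deformation is $x=y(t,X)=X+u(t,X)$. The symbols
$\nabla$ and $\dv$ refer to $X$, the symbols $\nabla_x$ and $\dv_x$ to $x$, and
a dot is the material time derivative. If $\sup|H|\le1/2$, then $y(t,\cdot)$ is
a diffeomorphism of $\R^3$ with $\det F\ge1/8$. This will be the case for our
solutions, so that the Eulerian and the Lagrangian descriptions are equivalent.

\subsection{The governing equations}

Let $z$ be the amount of solvent per reference volume and $\varrho=1/\det F$.
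The balances of momentum and of solvent, together with the kinematic relation,
read
\begin{equation}\label{Euler}
\varrho\dot v=\dv_x(T+\nu D),\qquad
\varrho\dot z=\dv_x(m\nabla_x\mu),\qquad \dot F=(\nabla_xv)F .
\end{equation}
Apart from the higher-order viscosity, this is the setting of \cite{RouSte23},
except that we refer $z$ and $\mu$ to the reference volume, so that the total
amount of solvent is conserved. The case of main interest is $\nu=0$.

\subsection{Constitutive relations}

Given a frame-indifferent and isotropic stored energy $W(F,z)$, we set
\[
T=\varrho W_FF^\top,\qquad \mu=W_z,\qquad
D=\eta(\nabla_xv+\nabla_xv^\top)+\eta'(\dv_xv)I ,
\]
and let the mobility $m=m(F,z)$ be positive. The model case is
\begin{equation}\label{swell}
W(F,z)=\varphi\big(F/\lambda(z)\big)+h(z),
\end{equation}
with an elastic energy $\varphi$, a swelling stretch $\lambda$, and a mixing
energy $h$.

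If $W_{zz}(I,z_*)>0$, we can use $\theta=\mu-W_z(I,z_*)$ as a variable in place
of $z$. The function $\Psi(H,\theta)=W(I{+}H,z)-\mu z$ satisfies $\Psi_H=W_F$
and $\Psi_\theta=-z$.

\subsection{The model}

Pulling \eqref{Euler} back to the reference configuration gives a system of the
form
\begin{subequations}\label{sys}
\begin{align}
&\dot v=\dv\big(\Psi_H(Z)+\nu\bbD(Z)\nabla v\big),\qquad v=\dot u,\quad H=\nabla u,
\label{sys1}\\
&{-}\partial_t\Psi_\theta(Z)=\dv\big(\bbK(Z)\nabla\theta\big)+\Pi,\qquad
\Pi=\bbB(Z)[\nabla\theta,\nabla\theta],\label{sys2}
\end{align}
\end{subequations}
with $\bbK=m(\det F)F^{-1}F^{-\top}$, with
$\bbD(Z)\nabla v=D\operatorname{Cof}F$, and with $\bbB=0$.

From now on we allow $\theta$ to take values in $\R^n$, $n\ge1$, and $\bbB(Z)$
to be any $\R^n$-valued bilinear map. This includes several diffusants with
cross-diffusion. It also includes classical thermoelasticity. There $\nu=0$,
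$\Psi$ is the free energy, $\theta_*+\theta$ is the temperature, and
\eqref{sys2} is the entropy balance, with $\bbK=k/(\theta_*{+}\theta)$ and
$\Pi=k\nabla\theta{\cdot}\nabla\theta/(\theta_*{+}\theta)^2$ for a conductivity
$k(Z)$.

\subsection{Energy balance}

The affine part of $\Psi$ does not enter \eqref{sys}, and we drop it. For
$\bbB=0$, testing \eqref{sys} by $v$ and $\theta$ gives
\[
\frac{\rm d}{{\rm d}t}\int_{\R^3}\frac{|v|^2}2+\Psi-\theta{\cdot}\Psi_\theta\dd X
+\int_{\R^3}\bbK\nabla\theta{:}\nabla\theta+\nu\bbD\nabla v{:}\nabla v\dd X=0 .
\]
For $\nu=0$ only $\nabla\theta$ is dissipated. In the linearized isotropic
system, any divergence-free solution of the wave equation with speed $\cs$,
together with $\theta=0$, is a solution with no dissipation at all.

\section{The analysis by vector fields and Fourier splitting}\label{sec-anal}

We consider the Cauchy problem for \eqref{sys} on $\R^3$ with
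\begin{equation}\label{IC}
u|_{t=0}=u_0,\qquad v|_{t=0}=v_0,\qquad\theta|_{t=0}=\theta_0 .
\end{equation}
We write $\|\cdot\|$ for the norm of $L^2(\R^3)$, $\mathscr S$ for the Schwartz
class, and $\lt=1+t$. The constants $c,C>0$ depend only on the constitutive
functions, and never on $\nu\in[0,1]$.

We ask for the following.
\begin{subequations}\label{ass}
\begin{align}
&\Psi,\bbK,\bbD,\bbB\text{ are $C^\infty$ near $Z=0$, and $\bbK(Z),\bbD(Z)$ are symmetric},\\
&\Psi(R^\top HR,\theta)=\Psi(H,\theta)\quad\text{for all }R\in{\rm SO}(3).\label{iso}
\intertext{By \eqref{iso}, the quadratic part of $\Psi$ necessarily has the form
\[
\tfrac12\big(\cs^2|H|^2+(\cp^2{-}\cs^2)(\tr H)^2+\gamma(\tr H^2-(\tr H)^2)\big)
-(\beta{\cdot}\theta)\tr H-\tfrac12\theta{\cdot}\alpha\theta
\]
with real numbers $\cs^2,\cp^2,\gamma$, a vector $\beta\in\R^n$, and a symmetric
matrix $\alpha$. We further ask that}
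&\cs^2>0,\quad\cp^2>0,\quad\alpha\text{ is positive definite},\label{stab}\\
&\beta\ne0,\label{coup}\\
&\bbK(0)\nabla\theta=\kappa\nabla\theta\ \text{ with a positive definite }
\kappa\in\R^{n\times n}_{\rm sym},\\
&\bbD(0)L=\eta(L+L^\top)+\eta'(\tr L)I\ \text{ with }\eta>0,\ 2\eta+\eta'>0 .
\end{align}
\end{subequations}
Nothing is assumed on the third and higher derivatives of $\Psi$ beyond
isotropy.

Let us check \eqref{ass} for the energy \eqref{swell}. Normalize
$\lambda(z_*)=1$, let $\varphi$ be stress-free at $I$ with shear modulus
$G_{\rm e}>0$ and bulk modulus $K_{\rm e}>0$, and let $h''(z_*)>0$. With
$\lambda'$ and $h''$ evaluated at $z_*$, one computes
\[
\alpha=\frac1{9K_{\rm e}\lambda'^2+h''},\qquad\beta=3\alpha K_{\rm e}\lambda',\qquad
\cs^2=G_{\rm e},\qquad\cp^2=\frac43G_{\rm e}+\alpha K_{\rm e}h''.
\]
Hence \eqref{stab} holds, and \eqref{coup} means $\lambda'(z_*)\ne0$. The latter
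cannot be dropped. If $\lambda$ is constant and $\nu=0$, then \eqref{sys} with
$\theta=0$ is pure elastodynamics, to which \cite{John84} applies. In
thermoelasticity, \eqref{coup} says that the thermal expansion coefficient is
nonzero.

Since $\dv(H^\top-(\tr H)I)=0$ for gradients, the value of $\gamma$ can be
changed without affecting \eqref{sys} or \eqref{iso}. On skew, deviatoric, and
spherical matrices, $\Psi_{HH}(0)$ has the eigenvalues $\cs^2-\gamma$,
$\cs^2+\gamma$, and $3\cp^2-2(\cs^2+\gamma)$. Taking $\gamma$ slightly larger
than $-\cs^2$, we may thus assume that
\begin{equation}\label{convex}
\Psi_{HH}(Z)\text{ and }-\Psi_{\theta\theta}(Z)\text{ are positive definite for small }|Z|.
\end{equation}

\begin{definition}[Smooth solutions]\label{def}
A \emph{smooth solution} on $[0,T)$ is a pair
$(u,\theta)\in C^\infty([0,T);\mathscr S)$ satisfying \eqref{sys} and
\eqref{IC} pointwise.
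\end{definition}

\begin{lemma}[Local solutions]\label{lem-loc}
There is $\delta_0>0$ such that data in $\mathscr S$ with
$\|Z(0)\|_{L^\infty}<\delta_0$ generate a unique smooth solution on a maximal
interval $[0,T_*)$ on which $\|Z\|_{L^\infty}<\delta_0$. If
$\sup_{t<T_*}\|Z\|_{L^\infty}<\delta_0$ and $\sup_{t<T_*}\|V\|_{H^4}<\infty$,
then $T_*=\infty$.
\end{lemma}

\begin{proof}
Add the equation $\dot H=\nabla v$, multiplied by $\Psi_{HH}(Z)$. By
\eqref{convex} we obtain a symmetric hyperbolic system coupled with a strongly
parabolic one. The parabolic unknown is $\theta$ if $\nu=0$, and $(v,\theta)$ if
$\nu>0$. For such systems and data in $H^s$, $s\ge4$, there is a unique solution
in $C([0,T];H^s)$, where $T$ depends on the $H^s$-norm of the data and on the
distance of their values from the boundary of the state space
\cite[Ch.\,II]{Kawa83}. As usual, Moser's inequalities make the $H^s$-energy
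estimate linear in the highest norm as long as the $H^4$-norm is bounded. Hence
$T$ can be taken independent of $s$.

The derivatives of $V$ up to any given order then solve a linear system of the
same symmetric form, with bounded smooth coefficients. We repeat its energy
estimate with the weight $\phi^2$, where
$\phi=\big((1{+}|X|^2)/(1{+}\delta|X|^2)\big)^p$. Since $|\nabla\phi|\le C_p\phi$
uniformly in $\delta\in(0,1)$, letting $\delta\to0$ shows that $V(t)\in\mathscr S$.
Time derivatives are given by the equations, and $u=u_0+\int_0^tv$.
\end{proof}

We use the eight vector fields
\[
\partial_t,\ \partial_1,\ \partial_2,\ \partial_3,\ \Omega_1,\ \Omega_2,\ \Omega_3,\
S=t\partial_t+X{\cdot}\nabla .
\]
Here $\Omega_j$ generates the rotations about the $j$-th axis. These act on
scalars, vectors, and matrices by $f(RX)$, $R^\top f(RX)$, and $R^\top f(RX)R$,
and the components of $\theta$ are scalars. Thus $\Omega_j$ is
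$(X{\times}\nabla)_j$ plus a constant matrix. For a word $a$ of length $|a|$ in
these eight letters, $\Gamma^a$ is the corresponding product, and
$\Gamma^a_\pm$ is the same product with $S$ replaced by $S\pm1$. We abbreviate
$\|\Gamma^{\le j}f\|=\sum_{|a|\le j}\|\Gamma^af\|$ and set
\[
V_a=(v_a,H_a,\theta_a)=\Gamma^aV,\qquad u_a=\Gamma_-^au .
\]

All letters commute with $\bbP$. All but $S$ commute with $\partial_t$, $\nabla$,
and $\dv$, while $\partial S=(S{+}1)\partial$. Consequently $v_a=\dot u_a$,
$H_a=\nabla u_a$, and
\begin{equation}\label{comm}
\Gamma^a_+\partial_t=\partial_t\Gamma^a,\qquad\Gamma_+^a\dv=\dv\Gamma^a,\qquad
\Gamma^a\nabla=\sum_bc_{ab}\nabla\Gamma^b .
\end{equation}
The $c_{ab}$ are real constants, with $c_{aa}=1$ and $|b|<|a|$ in all other
terms. A primed sum always runs over $|b|<|a|$.

The terms with $|b|<|a|$ will be removed by the following elementary device.
For finitely many words, let $d_a\ge0$ and
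$\dot E_a+c\,d_a\le C\sum'd_b+g_a$. Then, for a small $\tau>0$,
\begin{equation}\label{device}
\frac{\rm d}{{\rm d}t}\sum_a\tau^{|a|}E_a+\frac c2\sum_a\tau^{|a|}d_a
\le\sum_a\tau^{|a|}g_a .
\end{equation}

We also recall the weighted Sobolev inequalities, cf.\ \cite{KlaSid96,Side00},
\begin{equation}\label{Sob}
|X|\,|f(X)|\le C\sum_{|a|\le2}\|\Omega^af\|_{H^1},\qquad
|X|^{1/2}|f(X)|\le C\sum_{|a|\le2}\|\nabla\Omega^af\| ,
\end{equation}
valid when all $\Omega^af\in H^1$. Indeed, integration along rays shows that
$\int_{\mathbb S^2}|f(r\omega)|^2\dd\omega$ is bounded both by
$2r^{-2}\|f\|\|\nabla f\|$ and by $r^{-1}\|\nabla f\|^2$. One concludes by the
embedding $H^2(\mathbb S^2)\subset L^\infty(\mathbb S^2)$.

The next two lemmas concern the linear system
\begin{subequations}\label{lin}
\begin{align}
&\ddot u_a=\cs^2\Delta u_a+(\cp^2{-}\cs^2)\nabla\dv u_a-\nabla(\beta{\cdot}\vartheta_a)
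+\nu\sum_bc_{ab}\dv\big(\bbD(0)\nabla\dot u_b\big)+\dv G_a,\label{lin1}\\
&\alpha\dot\vartheta_a+\beta\dv\dot u_a=\sum_bc_{ab}\,\kappa\Delta\vartheta_b+\dv J_a,
\end{align}
\end{subequations}
for all $|a|\le j$, where $j\le22$. The unknowns are smooth in time with values
in $\mathscr S$, and the sources with values in every $H^s$.

\begin{lemma}[Damping of pressure waves]\label{lem-P}
Let $L=(\dv u_a,(I{-}\bbP)\dot u_a,\vartheta_a)_{|a|\le j}$,
$f=(G_a,J_a)_{|a|\le j}$, and $f_0=|\nabla|^{-1}L(0)$. Then
\begin{subequations}
\begin{align}
\|L(t)\|&\le C\lt^{-1/2}\|f_0\|_{H^1}
+C\int_0^t\langle t{-}s\rangle^{-1/2}\|f(s)\|_{H^1}\dd s,\label{P1}\\
\|\widehat L(t)\|_{L^1}+\|\nabla L(t)\|_{L^3}&\le C\lt^{-5/4}\|f_0\|_{H^3}
+C\int_0^t\langle t{-}s\rangle^{-5/4}\|f(s)\|_{H^3}\dd s .\label{P2}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
Fix $\xi\ne0$. Let $q_a$, $|\xi|p_a$, and $\phi_a$ be the Fourier transforms of
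$\dv u_a$, $\dv\dot u_a$, and $\vartheta_a$. Up to sources bounded by
$C|\xi||\widehat f|$, they solve
\begin{align*}
&\dot q_a=|\xi|p_a,\qquad
\dot p_a=-|\xi|(\cp^2q_a-\beta{\cdot}\phi_a)-\nu(2\eta{+}\eta')|\xi|^2\sum_bc_{ab}p_b,\\
&\alpha\dot\phi_a=-|\xi|\beta p_a-|\xi|^2\sum_bc_{ab}\kappa\phi_b .
\end{align*}
For this homogeneous system, put $\chi=|\xi|^2/(1+|\xi|^2)$ and
\[
e_a=\cp^2|q_a|^2+|p_a|^2+\alpha\phi_a{\cdot}\bar\phi_a,\qquad
d_a=|\xi|^2\big(|\phi_a|^2+\nu|p_a|^2\big),\qquad D_a=d_a+\sump_bd_b .
\]
The skew terms cancel in $\dot e_a$, so $\dot e_a+c\,d_a\le C\sum'd_b$. Since
$\sqrt\chi\le\min(1,|\xi|)$ and $\nu\le1$, we also have
\begin{align*}
\frac\chi{|\xi|}\frac{\rm d}{{\rm d}t}\operatorname{Re}\big((\beta{\cdot}\alpha\phi_a)\bar p_a\big)
&\le-\chi|\beta|^2|p_a|^2+C\sqrt{D_a}\sqrt{\chi e_a},\\
\frac\chi{|\xi|}\frac{\rm d}{{\rm d}t}\operatorname{Re}(p_a\bar q_a)
&\le-\chi\cp^2|q_a|^2+\chi|p_a|^2+C\sqrt{D_a}\sqrt{\chi e_a}.
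\end{align*}
Define
$I_a=\chi|\xi|^{-1}\operatorname{Re}\big((\beta{\cdot}\alpha\phi_a)\bar p_a+\frac12|\beta|^2p_a\bar q_a\big)$.
Then $|I_a|\le Ce_a$. By \eqref{coup} and $\chi|\phi_a|^2\le d_a$, it satisfies
$\dot I_a\le-c\chi e_a+CD_a$. For a small $\delta>0$, the function
$E_a=e_a+\delta I_a$ is thus equivalent to $e_a$, and
\[
\dot E_a+c\,(d_a+\chi e_a)\le C\sump_bd_b .
\]
By \eqref{device}, the propagator of the whole family is bounded by
$Ce^{-c\chi t}$. Duhamel's formula now gives
\[
|\widehat L(t)|\le C|\xi|e^{-c\chi t}|\widehat f_0|
+C\int_0^t|\xi|e^{-c\chi(t-s)}|\widehat f(s)|\dd s .
\]
It remains to use
\[
|\xi|^\ell e^{-c\chi t}\le C\lt^{-\ell/2}(1{+}|\xi|)^\ell\ \text{ for }\ell=1,\tfrac52,
\qquad
\big\||\xi|(1{+}|\xi|)^{-3}e^{-c\chi t}\big\|_{L^2_\xi}\le C\lt^{-5/4},
\]
together with $\|\nabla L\|_{L^3}\le C\||\nabla|^{3/2}L\|$.
\end{proof}

The shear parts $w_a=\bbP u_a$ of a solution of \eqref{lin} satisfy
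\begin{equation}\label{shear}
\ddot w_a-\cs^2\Delta w_a-\nu\eta\sum_bc_{ab}\Delta\dot w_b=\bbP\dv G_a .
\end{equation}
Fix a smooth $\zeta_0:\R^3\to[0,1]$, equal to $1$ on the unit ball and supported
in the ball of radius $2$. Set $\zeta(t,X)=\zeta_0(X/(\delta\lt))$, where
$\delta=\delta(\cs)>0$ is chosen in the next proof.

\begin{lemma}[Interior decay of shear waves]\label{lem-S}
Let $U_a=(\dot w_a,\nabla w_a)$, and suppose that
$\|\Gamma^{\le1}U_a\|+\lt\|\dv G_a\|\le B$ on $[0,T]$ for all $|a|\le j$. Then
$\|\zeta\nabla U_a\|\le CB\lt^{-1}$ on $[0,T]$ for all $|a|\le j$.
\end{lemma}

\begin{proof}
On bounded time intervals the claim is trivial, so let $t\ge1$. We have
$\partial_t=t^{-1}(S-X{\cdot}\nabla)$, and $|X|\le4\delta t$ on the support of
$\zeta$. Hence
\begin{equation}\label{int1}
\|\zeta\nabla\dot w_a\|\le B/t+4\delta\|\zeta\nabla^2w_a\|,\qquad
\|\zeta\ddot w_a\|\le B/t+4\delta\|\zeta\nabla\dot w_a\| .
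\end{equation}
The identity $\|\nabla g\|^2=\|\dv g\|^2+\|\operatorname{curl}g\|^2$, applied to
the rows of $\zeta\nabla w_a$, gives
\begin{equation}\label{int2}
\|\zeta\nabla^2w_a\|\le\|\zeta\Delta w_a\|+C_\delta B/t .
\end{equation}
Put $P_a=\|\zeta\Delta w_a\|^2$ and $Q_a=\nu^2\eta^2\|\zeta\Delta\dot w_a\|^2$.
By \eqref{shear}, \eqref{int1}, and \eqref{int2},
\[
\big\|\zeta\Delta(\cs^2w_a+\nu\eta\dot w_a)\big\|
\le16\delta^2\sqrt{P_a}+C\sump_b\sqrt{Q_b}+C_\delta B/t .
\]
The square of the left-hand side equals
\[
\cs^4P_a+Q_a+\nu\eta\cs^2\Big(\dot P_a-2\int\zeta\dot\zeta|\Delta w_a|^2\dd X\Big).
\]
Since $|\dot\zeta|\le C/t$, the last integral is at most $C\sqrt{P_a}\,B/t$.
Fixing $\delta$ small, we arrive at
\[
\nu\eta\cs^2\dot P_a+\tfrac12\cs^4P_a+Q_a\le C\sump_bQ_b+CB^2t^{-2}.
\]
By \eqref{device}, the sum $P=\sum\tau^{|a|}P_a$ satisfies
$\nu\dot P+cP\le CB^2t^{-2}$. For $t\ge t_0:=\max(1,4/c)$ this implies
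\[
\nu\frac{\rm d}{{\rm d}t}(t^2P)+\frac c2\,t^2P\le CB^2 .
\]
As $t_0^2P(t_0)\le CB^2$, we get $t^2P\le CB^2$, both for $\nu=0$ and for
$\nu>0$. Now use \eqref{int2} and \eqref{int1} again.
\end{proof}

Let $\mathcal C=\Psi_{HHH}(0)$, regarded as a symmetric bilinear map from pairs
of matrices to matrices. The last lemma shows that the force exerted by two
shear waves is a gradient, up to terms that decay faster.

\begin{lemma}[Interaction of shear waves]\label{lem-null}
Let $w_1,w_2$ be divergence-free, with all $\Gamma^aw_i(t)$ in every $H^s$. Then
\begin{align*}
\big\|\bbP\dv\mathcal C[\nabla w_1,\nabla w_2]\big\|
\le{}&C\sum_{\{i,k\}=\{1,2\}}\Big(\|\zeta\nabla^2w_i\|
+\lt^{-1}\|\Gamma^{\le1}\nabla w_i\|\Big)\|\nabla w_k\|_{L^\infty}\\
&+C\lt^{-3/2}\|\Gamma^{\le4}\nabla w_1\|\,\|\Gamma^{\le4}\nabla w_2\| .
\end{align*}
\end{lemma}

\begin{proof}
Write $X=r\omega$ with $|\omega|=1$, and let $\pi_\omega=I-\omega{\otimes}\omega$.
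If $g\perp\omega$, the half-turn $R$ about $\omega$ satisfies
$R^\top(g{\otimes}\omega)R=-g{\otimes}\omega$. By \eqref{iso}, the trilinear form
$\Psi_{HHH}(0)$ therefore vanishes on any three such matrices. In other words,
\begin{equation}\label{null}
\pi_\omega\,\mathcal C[g_1{\otimes}\omega,g_2{\otimes}\omega]\,\omega=0
\qquad\text{for }g_1,g_2\perp\omega .
\end{equation}

Let $w$ be divergence-free. Its tangential derivatives are bounded by
$r^{-1}|(X{\times}\nabla)w|$. So is $\omega{\cdot}\partial_rw$, up to a
constant, because $\dv w=0$. By the second inequality in \eqref{Sob},
\begin{equation}\label{polar}
\big|\nabla w-(\pi_\omega\partial_rw){\otimes}\omega\big|
\le Cr^{-1}\sum_{|a|\le1}|\Omega^aw|\le Cr^{-3/2}\|\Gamma^{\le3}\nabla w\| .
\end{equation}

Put $Y=\mathcal C[\nabla w_1,\nabla w_2]$ and $\sigma=\omega{\cdot}Y\omega$. Since
$\bbP$ annihilates $\nabla((1{-}\zeta)\sigma)$,
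\[
\|\bbP\dv Y\|\le\|\zeta\dv Y\|+\|\sigma\nabla\zeta\|+\|(1{-}\zeta)\dv(Y-\sigma I)\| .
\]
The first two terms are bounded by the first line of the assertion. In the third
one we have $r\ge\delta\lt$. The tangential derivatives of $Y-\sigma I$ are at
most $Cr^{-1}(|Y|+|(X{\times}\nabla)Y|)$, and their contribution is again
bounded by the first line. The radial part of the divergence is
\[
\partial_r(Y-\sigma I)\,\omega=\sum_l\omega_l\,\pi_\omega\Big(
\mathcal C[\nabla\partial_lw_1,\nabla w_2]+\mathcal C[\nabla w_1,\nabla\partial_lw_2]\Big)\omega .
\]
Apply \eqref{polar} to the divergence-free fields $w_i$ and $\partial_lw_i$. The
leading terms vanish by \eqref{null}. Each remaining term has one factor
estimated pointwise by \eqref{polar}, and we put the other factor in $L^2$. This
gives the second line of the assertion.
\end{proof}

We can now state the main result. We split $V=V^\perp+V^\parallel$ into its
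shear part and its longitudinal part,
\[
V^\perp=(\bbP v,\nabla\bbP u,0),\qquad
V^\parallel=\big((I{-}\bbP)v,\nabla(I{-}\bbP)u,\theta\big).
\]

\begin{theorem}[Global smooth solutions]\label{thm}
Assume \eqref{ass}. There are $\eps_0,C>0$ such that the following holds. Let
$\nu\in[0,1]$, and let $u_0,v_0,\theta_0\in\mathscr S$ satisfy
\[
\eps:=\big\|(1+|X|^2)^{25}(v_0,\nabla u_0,\theta_0)\big\|_{H^{50}}\le\eps_0 .
\]
Then problem \eqref{sys}, \eqref{IC} has a unique smooth solution on
$[0,\infty)$, and each $y(t,\cdot)$ is a diffeomorphism of $\R^3$. Moreover:
\begin{itemize}
\item[\rm(i)] For all $t\ge0$,
\[
\|V(t)\|_{H^{16}}\le C\eps,\qquad
\|V(t)\|_{W^{12,\infty}}\le\frac{C\eps}{1+t},\qquad
\|V^\parallel(t)\|\le C\eps\,\frac{\log(2+t)}{\sqrt{1+t}} .
\]
\item[\rm(ii)] If $\nu=0$, there is a divergence-free solution $w_+$ of
$\ddot w_+=\cs^2\Delta w_+$ with finite energy such that, for all $t\ge0$,
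\[
\|(\partial_t,\nabla)(\bbP u-w_+)(t)\|\le C\eps^2(1+t)^{-2/5}.
\]
\item[\rm(iii)] If $V^\nu$ denotes the solution with viscosity $\nu$ and the
given data, then
\[
\|V^\nu(t)-V^0(t)\|\le C\eps\nu(1+t),\qquad
\sup_{[0,\infty)\times\R^3}|V^\nu-V^0|\le C\eps\nu^{1/3}.
\]
\end{itemize}
\end{theorem}

In particular, the theorem applies to the inviscid swelling model
\eqref{Euler}--\eqref{swell} whenever $\lambda'(z_*)\ne0$, and to isotropic
thermoelasticity with nonzero thermal expansion. By (ii) at $t=0$, the wave
$w_+$ carries the initial shear part up to an error $O(\eps^2)$. So the energy of
inviscid solutions does not tend to zero in general.

The proof is a continuity argument on the decay rate $1/t$. This rate lets the
energy of order 22 grow only slowly. The slow growth suffices to show that the
force acting on shear waves is integrable in time. Hence the energy of order 16
stays bounded, which in turn recovers the decay rate.

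\begin{proof}
We may assume $\eps>0$, and consider the solution from Lemma~\ref{lem-loc}.

\step{Step 1: Continuity hypothesis and products}
Set
\[
\|V\|_j=\|\Gamma^{\le j}V\|,\qquad|V|_j=\sum_{|a|\le j}\|V_a\|_{L^\infty},\qquad
A(t)=|V|_{12}+\sum_{|a|\le12}\|\nabla\theta_a\|_{L^3}.
\]
At $t=0$, each time derivative can be replaced by at most two space derivatives
by means of \eqref{sys}. Hence
\begin{equation}\label{data}
A(0)+\sum_{|a|\le24}\big(\|V_a(0)\|+\|V_a(0)\|_{L^{6/5}}\big)\le C\eps .
\end{equation}
Suppose that, for some $T<T_*$ and some $\Lambda\ge1$,
\begin{equation}\label{boot}
A(t)\le\Lambda\eps\lt^{-1}\quad\text{on }[0,T].
\end{equation}
We take $\Lambda\eps\le1$ as small as needed, in terms of the constitutive
functions only. No constant below depends on $\Lambda$ or $T$.

By a {\it monomial} we mean a product $\phi(Z)V_{b_1}\cdots V_{b_p}$ of
components, with $\phi$ smooth, $p\ge2$, and $\sum|b_i|\le24$. Note that
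$\partial_tV_b$ and $\partial_lV_b$ are again of the form $V_{b'}$, with
$|b'|=|b|+1$. In a monomial, all factors except a longest one have length at
most $12$. With $j=\max|b_i|$, we thus have
\begin{equation}\label{prod}
\|\phi(Z)V_{b_1}\cdots V_{b_p}\|\le CA^{p-1}\|V\|_j .
\end{equation}
If two of the factors have the form $\nabla\theta_b$, one of them is not the
chosen longest factor and can be put in $L^3$. In this case also
\begin{equation}\label{prod2}
\|\phi(Z)V_{b_1}\cdots V_{b_p}\|_{L^{6/5}}\le CA\|V\|_j .
\end{equation}

\step{Step 2: The highest energy}
Let $|a|\le22$ and apply $\Gamma_+^a$ to \eqref{sys}. The linear part of
\eqref{sys} is rotation invariant. By \eqref{comm} and the chain rule, we obtain
$\dot H_a=\nabla v_a$ and
\begin{align*}
&\dot v_a=\dv\Big(\Psi_{HH}H_a+\Psi_{H\theta}\theta_a+r_a^1
+\nu\Big(\bbD\nabla v_a+\sump_bc_{ab}\bbD(0)\nabla v_b+r_a^2\Big)\Big),\\
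&{-}\partial_t\big(\Psi_{\theta H}H_a+\Psi_{\theta\theta}\theta_a+r_a^3\big)
=\dv\Big(\bbK\nabla\theta_a+\sump_bc_{ab}\kappa\nabla\theta_b+r_a^4\Big)+\Gamma_+^a\Pi ,
\end{align*}
where the coefficients are evaluated at $Z$. The remainders are sums of
monomials. Their factors have length at most $21$ in $r_a^1$ and $r_a^3$, and at
most $22$ in $r_a^2$ and $r_a^4$. In $\Gamma^a_+\Pi$, the only factor that can
be longer than $22$ is $\nabla\theta_a$. Hence \eqref{prod} gives
\begin{gather*}
\|\nabla r_a^1\|+\|r_a^2\|+\|\partial_tr_a^3\|+\|r_a^4\|\le CA\|V\|_{22},\\
\|\Gamma^a_+\Pi\|\le CA\big(\|V\|_{22}+\|\nabla\theta_a\|\big).
\end{gather*}

Test the two equations by $v_a$ and $\theta_a$ and add them. The two terms
$\theta_a{\cdot}\Psi_{\theta H}\dot H_a$ cancel. Time derivatives of the
coefficients are bounded by $CA$. By \eqref{convex}, the quantity
\[
E_a=\frac12\int|v_a|^2+\Psi_{HH}[H_a,H_a]-\Psi_{\theta\theta}[\theta_a,\theta_a]\dd X
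\]
is equivalent to $\|V_a\|^2$. As $Z$ is small, the terms with $\bbK$ and $\bbD$
are bounded below by a multiple of
$d_a=\|\nabla\theta_a\|^2+\nu\|\nabla v_a\|^2$. Young's inequality yields
\[
\dot E_a+c\,d_a\le C\sump_bd_b+CA\|V\|_{22}^2 .
\]
By \eqref{device}, \eqref{data}, \eqref{boot}, and Gronwall's lemma,
$\|V\|_{22}\le C\eps\lt^{C\Lambda\eps}$. For small $\Lambda\eps$ we thus have
\begin{equation}\label{high}
\|V(t)\|_{22}\le C\eps\lt^{1/20}.
\end{equation}

\step{Step 3: Reduction to the linear system}
Write
\[
\Psi_H(Z)=\Psi_{HH}(0)H-(\beta{\cdot}\theta)I+N(Z),\qquad
-\Psi_\theta(Z)=\alpha\theta+\beta\tr H+M(Z),
\]
where $N$ and $M$ vanish to second order at $0$. To put the nonlinear terms in
divergence form, we replace $\theta$ by $\vartheta=\theta+\alpha^{-1}M(Z)$ and
set
\begin{align*}
G&=N+(\beta{\cdot}\alpha^{-1}M)I+\nu\big(\bbD(Z)-\bbD(0)\big)\nabla v,\\
J&=\big(\bbK(Z)-\bbK(0)\big)\nabla\theta-\kappa\alpha^{-1}\nabla M .
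\end{align*}
Then $u_a$ and $\vartheta_a=\Gamma^a\vartheta$ solve \eqref{lin} with
\[
G_a=\Gamma^aG,\qquad J_a=\Gamma^aJ+\nabla\Delta^{-1}\Gamma_+^a\Pi .
\]
By \eqref{prod}, \eqref{prod2}, and $\|\nabla\Delta^{-1}g\|\le C\|g\|_{L^{6/5}}$,
\begin{equation}\label{sources}
\|(G_a,J_a,\Gamma^aM)\|_{H^i}\le CA\|V\|_{|a|+i+1}\qquad\text{for }|a|+i\le21 .
\end{equation}
Similarly, \eqref{data} shows that $\|f_0\|_{H^3}\le C\eps$ in
Lemma~\ref{lem-P}.

\step{Step 4: Decay estimates}
For $j\le17$, let $B_j(t)=\eps+\sup_{s\le t}\|V(s)\|_{j+4}$. We claim that
\begin{equation}\label{decay}
|V^\parallel|_j+|V^\perp|_j+\sum_{|a|\le j}\|\nabla\theta_a\|_{L^3}
+\sum_{|a|\le j+1}\|\zeta\nabla V_a^\perp\|\le\frac{CB_j(t)}{\lt}.
\end{equation}

By \eqref{sources} and $A\le\lt^{-1}$, the source in Lemma~\ref{lem-P} satisfies
$\|f(s)\|_{H^3}\le CB_j(t)\langle s\rangle^{-1}$ for $s\le t$. Since
\[
\int_0^t\langle t{-}s\rangle^{-5/4}\langle s\rangle^{-1}\dd s\le C\lt^{-1},
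\]
the left-hand side of \eqref{P2} is at most $CB_j/\lt$. The Fourier transform of
$\nabla(I{-}\bbP)u_a$ has the same modulus as that of $\dv u_a$. The difference
$\theta_a-\vartheta_a$ is bounded in $H^2\subset L^\infty\cap W^{1,3}$ by
$CB_j/\lt$, by \eqref{sources}. This proves \eqref{decay} for the first and the
third term.

Next, $\|V^\perp\|_i\le\|V\|_i$, because $\bbP$ commutes with all letters. By
\eqref{sources}, Lemma~\ref{lem-S} applies at order $j+1$ with $B=CB_j$. This
bounds the fourth term. For $|a|\le j$ we deduce
\[
\|\zeta V_a^\perp\|_{L^\infty}\le C\|\nabla(\zeta V_a^\perp)\|_{H^1}\le CB_j/\lt .
\]
Where $\zeta\ne1$ we have $|X|\ge\delta\lt$, and the first inequality in
\eqref{Sob} gives $|V_a^\perp|\le C\|V\|_{j+3}/\lt$. This proves \eqref{decay}.

Taking $j=17$ in \eqref{decay} and using \eqref{high}, we get
\begin{equation}\label{decay17}
A+|V^\parallel|_{17}+|V^\perp|_{17}+\sum_{|a|\le18}\|\zeta\nabla V_a^\perp\|
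\le C\eps\lt^{-19/20}.
\end{equation}
Finally, by \eqref{P1}, \eqref{sources}, \eqref{high}, and $A\le\lt^{-1}$,
\begin{equation}\label{L2decay}
\|V^\parallel\|_{17}\le C\eps\lt^{-1/2}
+C\eps\int_0^t\langle t{-}s\rangle^{-1/2}\langle s\rangle^{-19/20}\dd s
\le C\eps\lt^{-9/20}.
\end{equation}

\step{Step 5: The force acting on shear waves}
We claim that
\begin{equation}\label{force}
\|\bbP\dv\Gamma^aN\|\le C\eps^2\lt^{-7/5}\qquad\text{for }|a|\le16 .
\end{equation}
Write $N=\frac12\mathcal C[H,H]+N'+N''$. Here $N'$ is a quadratic polynomial each
of whose terms contains a factor $\theta$, and $N''$ vanishes to third order. By
\eqref{prod}, \eqref{high}, and \eqref{decay17},
\[
\|\dv\Gamma^aN''\|\le CA^2\|V\|_{17}\le C\eps^3\lt^{-37/20}.
\]

Since $\mathcal C$ is rotation invariant, $\Gamma^a\mathcal C[H,H]$ is a sum of
terms $\mathcal C[H_b,H_{b'}]$ with $|b|+|b'|=|a|$. We split each factor as
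$H_b=\nabla w_b+\nabla(I{-}\bbP)u_b$. Consider first a product with at least one
longitudinal factor; all products in $\Gamma^aN'$ are of this kind. We put that
factor in $L^2$ and the other one in $L^\infty$. By \eqref{decay17} and
\eqref{L2decay}, the divergence of the product is bounded in $L^2$ by
\[
C\|V^\parallel\|_{17}\big(|V^\parallel|_{17}+|V^\perp|_{17}\big)
\le C\eps^2\lt^{-9/20-19/20}=C\eps^2\lt^{-7/5}.
\]
The remaining products are $\mathcal C[\nabla w_b,\nabla w_{b'}]$.
Lemma~\ref{lem-null}, \eqref{high}, and \eqref{decay17} bound their contribution
by
\[
C\eps^2\lt^{-19/10}+C\lt^{-3/2}\|V\|_{20}^2\le C\eps^2\lt^{-7/5}.
\]
This proves \eqref{force}.

\step{Step 6: The lower energy and global existence}
Let $|a|\le16$ and test \eqref{shear} by $\dot w_a$. The multiple of the
identity in $G$ does not contribute, as $\dv\dot w_a=0$. The viscous part of $G$
contributes at most $C\nu A\|V\|_{17}\|\nabla\dot w_a\|$. Put
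\[
E_a=\|\dot w_a\|^2+\cs^2\|\nabla w_a\|^2,\qquad d_a=\nu\|\nabla\dot w_a\|^2 .
\]
By \eqref{force}, \eqref{high}, \eqref{decay17}, and Young's inequality,
\[
\dot E_a+c\,d_a\le C\sump_bd_b+C\eps^2\lt^{-7/5}\sqrt{E_a}+C\eps^4\lt^{-9/5}.
\]
Both powers of $\lt$ are integrable. Hence \eqref{device} and \eqref{data} give
$\|V^\perp\|_{16}\le C\eps$. Together with \eqref{L2decay}, this yields
\begin{equation}\label{low}
\|V(t)\|_{16}\le C\eps\quad\text{on }[0,T].
\end{equation}

Thus $B_{12}\le C\eps$, and \eqref{decay} with $j=12$ shows that
\[
A(t)\le C_0\eps\lt^{-1}\quad\text{on }[0,T],
\]
with $C_0\ge1$ independent of $\Lambda$, $T$, and $\nu$. By \eqref{data}, we may
also assume $A(0)\le C_0\eps$. Choose $\Lambda=2C_0$, and then $\eps_0$ so small
that $\Lambda\eps_0$ meets all the above requirements and is less than
$\min(\delta_0,1)/2$. Since $A$ is continuous, \eqref{boot} and \eqref{low} hold
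on all of $[0,T_*)$. Lemma~\ref{lem-loc} gives $T_*=\infty$ and uniqueness. As
$|H|\le1/2$, each $y(t,\cdot)$ is a diffeomorphism.

\step{Step 7: Long-time behavior}
The first two estimates in (i) are contained in \eqref{low} and \eqref{boot}.
For the third one, use \eqref{P1} with $j=0$. By \eqref{sources} and
\eqref{low}, we now have $\|f(s)\|_{H^1}\le C\eps^2\langle s\rangle^{-1}$, and
\[
\int_0^t\langle t{-}s\rangle^{-1/2}\langle s\rangle^{-1}\dd s\le C\lt^{-1/2}\log(2+t).
\]

If $\nu=0$, then $w=\bbP u$ solves $\ddot w-\cs^2\Delta w=\bbP\dv N$. By
\eqref{force}, the $L^2$-norm of the right-hand side has integral at most
$C\eps^2\lt^{-2/5}$ over $[t,\infty)$. The free wave group is unitary in the
energy norm, so Duhamel's formula, integrated from $t=\infty$, defines $w_+$ and
proves (ii).

\step{Step 8: Vanishing viscosity}
Let $V'=(v',H',\theta')=V^\nu-V^0$ and $Z'=(H',\theta')$. We subtract the two
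systems and write
\[
D\Psi(Z^\nu)-D\Psi(Z^0)=\overline\Psi Z',\qquad
\overline\Psi=\int_0^1D^2\Psi(Z^0+sZ')\dd s .
\]
The matrix $\overline\Psi$ is symmetric, its diagonal blocks have the signs
\eqref{convex}, and $|\partial_t\overline\Psi|\le C\eps\lt^{-1}$. The difference
of the two fluxes is $\bbK(Z^\nu)\nabla\theta'+O(\eps\lt^{-1}|Z'|)$. The
difference of the two terms $\Pi$ is $O(\eps\lt^{-1}(|Z'|+|\nabla\theta'|))$. By
\eqref{low}, the viscous term $\nu\dv(\bbD(Z^\nu)\nabla v^\nu)$ is a source of
size $C\nu\eps$ in $L^2$.

The computation of Step~2, with $\overline\Psi$ in place of $D^2\Psi(Z)$,
therefore gives an energy $E'$ equivalent to $\|V'\|^2$ such that
\[
\dot E'\le C\eps\lt^{-1}E'+C\nu\eps\sqrt{E'},\qquad E'(0)=0 .
\]
Decreasing $\eps_0$ so that $C\eps_0\le1$, we obtain $\|V'(t)\|\le C\nu\eps\lt$.
Finally, $\|V'\|_{L^\infty}\le C\|V'\|^{1/2}\|V'\|_{H^3}^{1/2}$. Combining this
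with (i) gives
\[
\|V'(t)\|_{L^\infty}\le C\eps\min\big((\nu\lt)^{1/2},\lt^{-1}\big)\le C\eps\nu^{1/3},
\]
which proves (iii).
\end{proof}

\end{document}
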